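\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}

\title{A sharp Durfee--Yau inequality for surface singularities in $\CC^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the geometric genus $p_g$ of an arbitrary isolated surface singularity in $\CC^3$ in terms of its Milnor number $\mu$, its general plane section and the class of its tangent cone. In every multiplicity $\nu$, the bound is attained both with reduced and with non-reduced tangent cone. We deduce that $6p_g\leq\mu-\nu+1$, with equality exactly when the projectivized tangent cone is smooth. This is the generalized Yau conjecture for surfaces, and it implies Durfee's inequality $6p_g\leq\mu$ for hypersurfaces.
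\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \textit{Mathematics Subject Classification}: Primary: 32S25. Secondary: 14B05, 14J17.}
\footnotetext{\textit{Keywords}: Surface singularity; Milnor number; Geometric genus; Polar curve.}}

\section{Introduction}

Let $X=\{f=0\}\subset(\CC^3,0)$ be an isolated surface singularity with multiplicity $\nu\geq 2$, Milnor number $\mu$ and geometric genus $p_g$. In 1978 Durfee \cite{Du} conjectured that $6p_g\leq\mu$. (His conjecture covered all complete intersections, for which it is false \cite{KeN}.) For weighted homogeneous $f$, Xu and Yau \cite{XY} obtained the stronger bound
\begin{equation}\label{yau}
6p_g\leq\mu-\nu+1.
\end{equation}
Yau's geometric conjecture, see \cite{YZ}, is the analogue of this bound in $n$ variables, and its generalized form drops weighted homogeneity. For surfaces it predicts that (\ref{yau}) always holds, with equality if and only if the initial form $f_\nu$ of $f$ defines a smooth plane curve.

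Durfee's inequality was proved by Tomari \cite{To} for $\nu=2$, by Ashikaga \cite{As} for $\nu=3$, by N\'emethi \cite{Ne} for suspensions and by Melle-Hern\'andez \cite{Me} for absolutely isolated singularities. Koll\'ar and N\'emethi \cite{KoN} proved it when the link is an integral homology sphere, and Enokizono \cite{En} when the exceptional set of the minimal resolution has positive Euler characteristic. The generalized Yau conjecture in higher dimensions is the subject of the recent preprint \cite{GY}. We use nothing from that preprint, and we have not checked whether its range includes (\ref{yau}). The two inequalities below are stronger than the conjectured one.

Let $\mu'$ be the Milnor number and $r$ the number of branches of the section of $X$ by a general plane through $0$. Write the projectivized tangent cone as
$$C:=\{f_\nu=0\}=\sum n_jC_j\subset\PP^2,$$
with the $C_j$ distinct and irreducible. Denote by $c_j$ the degree of the dual curve of $C_j$, with $c_j=0$ for a line, and call $c:=\sum n_jc_j$ the {\it class} of $C$. Our main result, Theorem \ref{main}, is that
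\begin{equation}\label{ineq}
12p_g+\mu'+3(r-1)\leq 2\mu+c
\end{equation}
for every $X$. In Section \ref{families} we give two families, containing singularities of every multiplicity, for which equality holds.

In Section \ref{extremal} we deduce that
\begin{equation}\label{ineq2}
\mu-\nu+1-6p_g\ \geq\ \tfrac12\left(\mu'-(\nu-1)^2\right)\ \geq\ 0,
\end{equation}
and that the left hand side vanishes if and only if $C$ is smooth.

The proof of (\ref{ineq}) is in Section \ref{proof}. By Laufer's formula one has to bound $-K^2$, where $K$ is the canonical cycle of a resolution. The divisor of the Jacobian of two general linear forms, together with Teissier's formulas for polar curves, expresses $-K^2$ as $\mu+\mu'$ minus correction terms. We estimate these terms on the minimal resolution of the normalized blow-up of $X$, treating separately the curves which dominate a component of $C$ and those which do not.

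\section{Resolutions and polar curves}\label{prelim}

We need two classical formulas. The first is due to Laufer \cite{La}, and the second to Teissier \cite[Ch.~II, Proposition 1.2]{Te}. We write $\chi$ for the topological Euler characteristic.

\begin{proposition}\label{classical}
\begin{enumerate}
\item For any resolution of $X$, with reduced exceptional curve $E$ and canonical cycle $K$,
$$1+\mu=12p_g+K^2+\chi(E).$$
\item If $g\in\CC\{x_1,\ldots,x_n\}$ and $g|_{x_n=0}$ both define isolated singularities, then
$$\dim\CC\{x_1,\ldots,x_n\}/(g,\partial_1g,\ldots,\partial_{n-1}g)=\mu(g)+\mu(g|_{x_n=0}).$$
\end{enumerate}
\end{proposition}

Blow up the maximal ideal $\mathfrak m$ of $X$, normalize, and let $Y$ be the minimal resolution of the resulting surface. We get morphisms
$$\pi\colon Y\to X,\qquad \varphi\colon Y\to\PP^2.$$
Let $E=\sum E_i$ be the reduced exceptional curve of $\pi$. It is connected, because $X$ is normal, but it need not have normal crossings. We have $\mathfrak m\oo_Y=\oo_Y(-Z)=\varphi^*\oo(1)$ for a cycle $Z=\sum m_iE_i\geq E$. Set
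$$l_i:=-Z\cdot E_i\geq0,\qquad L:=\sum_{l_i>0}E_i,\qquad N:=E-L.$$
The components of $N$ are the curves contracted by the map from $Y$ to the normalized blow-up. By minimality,
\begin{equation}\label{nefN}
K\cdot E_i\geq 0\quad\text{for } E_i\leq N.
\end{equation}

The projection formula gives $\varphi_*Z=C$. The strict transform of a general plane section of $X$ is the pull-back by $\varphi$ of a general line, and so consists of $\sum l_i$ disjoint discs transverse to $E$. Therefore
\begin{equation}\label{ZZ}
-Z^2=\sum m_il_i=\nu,\qquad -Z\cdot E=\sum l_i=r.
\end{equation}

For $v\in\CC^3$ let $f_v$ be the derivative of $f$ in the direction $v$. For general $v$ write
$$\dv(\pi^*f_v)=J+\Pi_v,$$
where $J$ is supported on $E$ and $\Pi_v$ has no component in $E$. The cycle $J$ does not depend on $v$. The {\it polar curves} $\Pi_v$ move in a linear system whose base locus $B$ is a finite subset of $E$. We fix two general members $\Pi=\Pi_v$ and $\Pi'=\Pi_{v'}$. Intersection numbers of non-compact curves are always counted at the points of $E$.

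\begin{lemma}\label{polar}
We have $\Pi\cdot J+\Pi\cdot\Pi'=\mu+\mu'$ and $\Pi\cdot Z=\mu'+\nu-1$.
\end{lemma}
\begin{proof}
Since $X$ is Cohen--Macaulay, $\dim\oo_{X,0}/(f_v,h)=\Pi\cdot\dv(\pi^*h)$ whenever the left hand side is finite. The vectors $v,v'$ span a general plane. Taking $h=f_{v'}$, the first equality follows from Proposition \ref{classical}(2) with $n=3$.

Now let $\{h=0\}$ be a general plane containing $v$. As $[v]\notin C$, the corresponding line of $\PP^2$ avoids the finite set $\varphi(\Pi\cap E)\subset C$. Hence $\Pi\cdot\dv(\pi^*h)=\Pi\cdot Z$. The second equality follows from Proposition \ref{classical}(2) applied to $f|_{h=0}$, because $f$ has order $\nu$ on the line $\CC v$.
\end{proof}

Choose general linear coordinates $x,y,z$ with $v=\partial/\partial z$. The form $dx\wedge dy/f_z$ generates $\omega_X$, and its divisor on $Y$ is $K$. Thus
$$\dv\left(\pi^*(dx\wedge dy)\right)=M+\Pi,\qquad M:=K+J.$$
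The cycle $M$ is known as the Mather discrepancy divisor. The two local facts in the next lemma are standard: see \cite{HP,BFP} for the first and \cite{LT} for the second. We include the proofs.

\begin{lemma}\label{local}
\begin{enumerate}
\item $M=2Z-L+R$, where $R$ is effective and supported on $N$.
\item Let $E_i\leq L$ map onto $C_j$ with degree $d_i$. Then $\Pi$ meets $E_i\setminus B$ in at most $d_ic_j$ points, counted with multiplicity.
\end{enumerate}
\end{lemma}
\begin{proof}
Take coordinates $(u,w)$ at a general point of a component $E_i$, with $E_i=\{u=0\}$.

(1) There $x$ is $u^{m_i}$ times a unit, and $t:=y/x$ is holomorphic. So
$$dx\wedge dy=x^2\left(m_i\frac{du}{u}+\eta\right)\wedge dt,$$
with $\eta$ a holomorphic $1$-form. If $E_i\leq L$, then $t$ is not constant on $E_i$, and this form has order exactly $2m_i-1$ along $E_i$. If $E_i\leq N$, then $t=t_0+ut_1$ with $t_0$ constant. In that case $\frac{du}{u}\wedge dt=du\wedge dt_1$ is holomorphic, and the order is at least $2m_i$.

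(2) Write $\pi(u,w)=u^{m_i}a(u,w)$, where $a$ takes values in $\CC^3\setminus\{0\}$. For $u\neq0$ the tangent plane of $X$ is spanned by $m_ia+u\,\partial_ua$ and $\partial_wa$. As $u\to0$ it tends to the plane spanned by $a(0,w)$ and $\partial_wa(0,w)$, which corresponds to the tangent line of $C_j$ at $[a(0,w)]$. So the map $[f_x:f_y:f_z]$, defined by the polar system, restricts on $E_i$ to the composition of $\varphi$ with the Gauss map of $C_j$. Hence the moving part of the system induced on the normalization of $E_i$ has degree $d_ic_j$. Its fixed part lies over $B$.
\end{proof}

\section{The families with equality}\label{families}

\subsection{Nodal tangent cones}

Let $C=\{f_\nu=0\}$ be a reduced curve, possibly reducible, whose only singularities are $k\geq0$ nodes. Take $f=f_\nu+f_{\nu+1}$, where $f_{\nu+1}$ is a form of degree $\nu+1$ which vanishes at none of the nodes. Then $X$ is superisolated, and (see \cite{LMN})
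$$\mu=(\nu-1)^3+k,\qquad p_g=\binom{\nu}{3}.$$
A general plane section is an ordinary $\nu$-fold point, so $\mu'=(\nu-1)^2$ and $r=\nu$. Pl\"ucker's formula gives $c=\nu(\nu-1)-2k$. Both sides of (\ref{ineq}) are equal to
$$(\nu-1)(2\nu^2-3\nu+2).$$

\subsection{Multiple planes}

Take $f=x^\nu+y^{2\nu}+z^{2\nu}$. Then $C$ is a line counted $\nu$ times, so $c=0$, and
$$\mu=(\nu-1)(2\nu-1)^2,\qquad \mu'=(\nu-1)(2\nu-1),\qquad r=\nu.$$
By \cite{MT}, $p_g$ is the number of triples of positive integers with $2a_1+a_2+a_3\leq2\nu$. Summing over $j=\nu-a_1$,
$$p_g=\sum_{j=1}^{\nu-1}\binom{2j}{2}=\frac{\nu(\nu-1)(4\nu-5)}{6}.$$
Both sides of (\ref{ineq}) are equal to $2(\nu-1)(2\nu-1)^2$.

\section{The inequality}\label{proof}

We keep the notation of Section \ref{prelim} and start from an exact formula.

\begin{lemma}\label{identity}
We have
$$12p_g=2\mu+\mu'+1-\left(\Pi\cdot\Pi'+M\cdot\Pi\right)-\left(M\cdot K+\chi(E)\right).$$
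\end{lemma}
\begin{proof}
The divisor $J+\Pi$ is principal, so $J\cdot K=-\Pi\cdot K$. Using $K=M-J$ twice, and then Lemma \ref{polar},
\begin{align*}
-K^2&=-M\cdot K-\Pi\cdot K=-M\cdot K-M\cdot\Pi+J\cdot\Pi\\
&=\mu+\mu'-\Pi\cdot\Pi'-M\cdot\Pi-M\cdot K.
\end{align*}
Now substitute in Proposition \ref{classical}(1).
\end{proof}

The next two lemmas bound the two brackets from below. For a reduced curve $D\subset Y$, let $\delta_q(D)$ be its delta invariant at $q$, and set $\delta(D):=\sum_q\delta_q(D)$. The number $\delta(L)$ will appear in the two bounds with opposite signs.

\begin{lemma}\label{first}
We have $\Pi\cdot\Pi'+M\cdot\Pi\geq 2(\mu'+\nu-1)-c-\delta(L)$.
\end{lemma}
\begin{proof}
Since $\Pi$ has no component in $E$, Lemmas \ref{local}(1) and \ref{polar} give
$$M\cdot\Pi\geq(2Z-L)\cdot\Pi=2(\mu'+\nu-1)-L\cdot\Pi.$$
It remains to show that
\begin{equation}\label{LPi}
L\cdot\Pi\leq c+\Pi\cdot\Pi'+\delta(L).
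\end{equation}
As $\varphi_*Z=C$, the sum of the degrees $d_i$ of the curves $E_i$ mapping onto $C_j$ is at most $n_j$. So by Lemma \ref{local}(2) the points outside $B$ contribute at most $c$ to $L\cdot\Pi$.

Let $q\in B\cap L$. Denote by $\mathfrak b\subset\oo_{Y,q}$ the base ideal of the polar system, and by $g,g'\in\mathfrak b$ local equations of $\Pi,\Pi'$. Let $A:=\oo_{L,q}$, with normalization $\widetilde A$. Since $v$ is general, $g$ has the least possible order on each branch of $L$ at $q$, that is, $g\widetilde A=\mathfrak b\widetilde A$. Therefore
\begin{align*}
(L\cdot\Pi)_q=\dim\widetilde A/\mathfrak b\widetilde A&\leq\dim\widetilde A/\mathfrak bA=\delta_q(L)+\dim A/\mathfrak bA\\
&\leq\delta_q(L)+\dim\oo_{Y,q}/(g,g')=\delta_q(L)+(\Pi\cdot\Pi')_q.
\end{align*}
Summing over $q$ we obtain (\ref{LPi}).
\end{proof}

\begin{lemma}\label{second}
We have $M\cdot K+\chi(E)\geq 3r-2\nu+\delta(L)$. The inequality is strict if $r=1$.
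\end{lemma}
\begin{proof}
Let $s$ be the number of components of $N$, and set $U:=Z-E\geq0$.

By Lemma \ref{local}(1), the cycle $M-(2Z-E)=N+R$ is effective and supported on $N$. Hence (\ref{nefN}) gives
$$M\cdot K\geq(2Z-E)\cdot K.$$
If $E$ has $r_q$ branches at $q$, then $\delta_q(E)\geq r_q-1$. By adjunction,
$$\chi(E)=-E\cdot(K+E)+\sum_q\left(2\delta_q(E)-r_q+1\right)\geq-E\cdot(K+E)+\delta(E).$$
Since $E$ is connected and $L\neq0$, we can add the components of $N$ to $L$ one at a time, each meeting the curve already built. Every step increases $\delta$, so $\delta(E)\geq\delta(L)+s$. Finally (\ref{ZZ}) gives $Z\cdot U=r-\nu$, and then
$$-E^2=-(Z-U)^2=2r-\nu-U^2.$$
Putting these together,
\begin{equation}\label{step}
M\cdot K+\chi(E)\geq 2r-\nu+\delta(L)+s+\left(2U\cdot K-U^2\right).
\end{equation}

The cycle $K$ may be negative on components of $L$, so we compare with the minimal resolution $Y_0$ of $X$. The morphism $\rho\colon Y\to Y_0$ is a composition of $b\geq0$ blow-ups. Let $F_1,\ldots,F_b$ be the total transforms on $Y$ of their exceptional curves. They are pairwise orthogonal, they are orthogonal to pull-backs from $Y_0$, and $F_k^2=-1$. Write
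$$K=\rho^*K_0+\sum F_k,\qquad U=\rho^*U_0+\sum t_kF_k,\qquad Z=\rho^*Z_0+\sum z_kF_k.$$
The cycle $U_0=\rho_*U$ is effective, $K_0$ is non-negative on every exceptional curve, and the intersection form is negative definite. Thus
$$2U\cdot K-U^2=2U_0\cdot K_0-U_0^2+\sum\left(t_k^2-2t_k\right)\geq-b.$$
By (\ref{step}), it suffices to prove that $b-s\leq\nu-r$, with strict inequality if $r=1$.

Exactly $b$ components of $E$ are contracted by $\rho$, and at least $b-s$ of them lie in $L$. Let $E_i\leq L$ be one of these. We claim that $m_i\geq2$. All the numbers $z_k=-Z\cdot F_k$ are non-negative. We have $E_i\leq F_k$ for some $k$, and for this $k$ we get $z_k\geq l_i\geq1$. Moreover $E_i\leq\rho^*Z_0$, because the support of $Z_0=\rho_*Z$ is the whole exceptional curve of $Y_0$, which contains the point $\rho(E_i)$. This proves the claim. Hence
$$b-s\leq\sum(m_i-1)l_i=\nu-r.$$

If $r=1$, then $L$ is irreducible and $E$ has $s+1$ components. They are not all contracted by $\rho$, since $X$ is singular. So $b-s\leq0<\nu-r$.
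\end{proof}

\begin{theorem}\label{main}
Every isolated surface singularity $X\subset(\CC^3,0)$ satisfies
$$12p_g+\mu'+3(r-1)\leq 2\mu+c.$$
The inequality is strict if $r=1$.
\end{theorem}
\begin{proof}
By Lemmas \ref{first} and \ref{second}, the sum of the two brackets in Lemma \ref{identity} is at least
$$2(\mu'+\nu-1)-c+3r-2\nu=2\mu'+3r-2-c,$$
and it is larger if $r=1$. Therefore $12p_g\leq2\mu-\mu'-3r+3+c$, strictly if $r=1$.
\end{proof}

\section{The case $6p_g=\mu-\nu+1$}\label{extremal}

Eliminating $r$ and $c$ from Theorem \ref{main} leads to the following statement.

\begin{theorem}\label{thmyau}
Every isolated surface singularity $X\subset(\CC^3,0)$ satisfies
$$\mu-\nu+1-6p_g\ \geq\ \tfrac12\left(\mu'-(\nu-1)^2\right)\ \geq\ 0.$$
Moreover $6p_g=\mu-\nu+1$ if and only if $C$ is a smooth curve.
\end{theorem}
\begin{proof}
The number $\mu'$ is the intersection multiplicity of the two partial derivatives of a function of two variables of order $\nu$. So $\mu'\geq(\nu-1)^2$, with equality if and only if the initial form of that function has no multiple factor. For a general plane section, this happens if and only if $C$ is reduced.

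Set $\Delta:=\mu-\nu+1-6p_g$. Theorem \ref{main} can be rewritten as
\begin{equation}\label{Delta}
2\Delta\geq\mu'-(\nu-1)^2+\theta,\qquad \theta:=\nu(\nu-1)-c-3(\nu-r).
\end{equation}
Let $e_j:=\deg C_j$. We have $\nu=\sum n_je_j$, $r\geq\sum e_j$ and $c_j\leq e_j(e_j-1)$. Hence
$$\theta\geq\sum_j e_j\bigl(n_j(\nu-e_j)-3(n_j-1)\bigr).$$
The terms with $n_j=1$ are non-negative. So are those with $n_j\geq3$, because $\nu-e_j\geq n_j-1$. A term with $n_j=2$ is positive unless $\nu-e_j=1$, which forces $C$ to be a double line. Thus $\theta\geq0$ if $C$ is not a double line.

If $C$ is a double line, then $c=0$, and either $r=2$, $\theta=2$, or $r=1$, $\theta=-1$. In the latter case (\ref{Delta}) is a strict inequality between integers. So $2\Delta\geq\mu'-(\nu-1)^2$ in all cases.

Suppose that $\Delta=0$. Then $\mu'=(\nu-1)^2$, so $C$ is reduced and $r=\nu$. B\'ezout's theorem for $C$ and a general polar of $C$, combined with Proposition \ref{classical}(2) for $n=2$, gives the Pl\"ucker formula
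$$\theta=\nu(\nu-1)-c=\sum_{p\in{\rm Sing}\,C}\left(\mu_p(C)+{\rm mult}_p(C)-1\right).$$
Each term is positive, while $\theta\leq0$ by (\ref{Delta}). Therefore $C$ is smooth.

Conversely, suppose that $C$ is smooth. Then $\mu=(\nu-1)^3$, and one blow-up resolves $X$, with
$$E\cong C,\qquad E^2=-\nu,\qquad K=(2-\nu)E,\qquad \chi(E)=\nu(3-\nu).$$
Proposition \ref{classical}(1) gives $6p_g=\nu(\nu-1)(\nu-2)=\mu-\nu+1$.
\end{proof}

\begin{remark}
Let $\sigma$ be the signature of the Milnor fibre of $X$, and $\mu_0$ the first Betti number of its link. By \cite{Du}, $\sigma=4p_g-\mu-\mu_0$. Theorem \ref{thmyau} therefore gives
$$-\sigma\geq 2p_g+\nu-1+\mu_0,$$
with equality if and only if $C$ is smooth. This sharpens the bound $-\sigma\geq1+\mu_0$ of \cite{KoN}.
\end{remark}

\end{document}
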